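# Tori can be triangulated with exponentially fewer than $2^n$ vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1988 Kühnel and Lassmann triangulated the $n$-torus with $2^{n+1}-1$ vertices, and Lutz conjectured that this is optimal. We disprove the conjecture by an exponential factor: for all large $n$ the torus has a combinatorial triangulation with fewer than $1.999^n$ vertices. We also show that its covering type is at most $2^{n/2+o(n)}$. Finally, we triangulate $\mathbb{CP}^n$ with $e^{O(\sqrt n)}$ vertices, which is optimal up to the constant in the exponent.

## 1. Introduction

Let $\Delta(X)$ be the least number of vertices of a simplicial complex homeomorphic to $X$. Let $\operatorname{ct}(X)\le\Delta(X)$ be the least number of vertices of a simplicial complex homotopy equivalent to $X$. This is the covering type of Karoubi and Weibel [KW]. For closed surfaces, $\Delta$ was determined by Ringel and by Jungerman and Ringel, and $\operatorname{ct}$ by Borghini and Minian [BM]. In high dimensions the basic test cases are tori and projective spaces.

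**Tori.** The best known upper bound for $T^n=(S^1)^n$ is due to Kühnel and Lassmann [KL]:
$$\operatorname{ct}(T^n)\le\Delta(T^n)\le 2^{n+1}-1 .$$
Lutz [L, Conjecture 21] conjectured that $\Delta(T^n)=2^{n+1}-1$. This is classical for $n\le2$, and Lee, Lim and Nevo [LLN] recently proved it for $n=3$. They conjectured further that every complex with the cohomology ring of $T^n$ has at least $2^{n+1}-1$ vertices [LLN, Section 4]. The best general lower bound is $\operatorname{ct}(T^n)\ge e^{\Omega(\sqrt n)}$, due to Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [FHM+].

Our main theorem disproves both conjectures.

**Theorem A.** *Let $\gamma=\frac53-\log_23=0.0817\ldots$ Then*
$$\Delta(T^n)=O\big(n^{63}\,2^{(1-\gamma/63)n}\big),\qquad\text{where } 2^{1-\gamma/63}=1.9982\ldots$$
*Moreover $\Delta(T^n)<2^n$ for every $n\ge10^6$. The triangulations consist of straight simplices in a flat torus, so they are combinatorial triangulations of the standard PL torus.*

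Up to homotopy, the conjectured exponent is too large by a factor of at least two.

**Theorem B.** $\operatorname{ct}(T^n)\le 2^{\,n/2+O(\sqrt{n\log n})}$.

**Projective spaces.** Adiprasito, Avvakumov and Karasev [AAK] found the first subexponential triangulations of $\mathbb{RP}^n$, and [FHM+] proves $\Delta(\mathbb{RP}^n)=e^{\Theta(\sqrt n)}$. The same paper proves $\operatorname{ct}(\mathbb{CP}^n)\ge e^{\Omega(\sqrt n)}$. The known upper bounds for $\Delta(\mathbb{CP}^n)$ are far larger. Datta and Spreer [DS] obtain $e^{O(n\log n)}$, and a preprint of Sarkar [Sa] states the bound $(4^{n+1}-1)/3$. We close this gap.

**Theorem C.** *We have $\Delta(\mathbb{CP}^n)\le e^{17\sqrt{n+1}}$. Hence both $\Delta(\mathbb{CP}^n)$ and $\operatorname{ct}(\mathbb{CP}^n)$ are $e^{\Theta(\sqrt n)}$.*

The three proofs are independent. We do not improve the lower bound for tori, and it remains open whether $\Delta(T^n)$ grows exponentially.

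**Idea of Theorem A.** A periodic triangulation of $\mathbb R^n$ descends to a simplicial complex when an edge can be recovered from the orbits of its endpoints. We subdivide $\mathbb R^m$ using vertices of six colours, so that an edge between vertices of equal colour changes at most $m/6$ coordinates. We then triangulate the product of $63$ copies so that every edge has equal colours in at least one factor. In that factor, an error-correcting code identifies a translation applied to one endpoint. We can therefore divide by a code of exponential size, acting on all the factors at once.

## 2. Preliminaries

We use regular subdivisions and pulling triangulations; see [DRS].

Let $\mathcal P$ be a polytopal complex and $h$ a real function on its vertices. Subdivide each cell by lifting its vertices to height $h$ and projecting the lower faces of the convex hull. This gives a polytopal complex $\mathcal P[h]$ with the same vertices. It does not change if an affine function is added to $h$.

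Suppose $u,v$ are vertices of a cell of $\mathcal P[h]$ contained in the cell $P$ of $\mathcal P$. The lifted segment $uv$ then lies in the lower hull. So every random vertex $w$ of $P$ satisfies
$$\mathbb E\,w=\frac{u+v}2\quad\Longrightarrow\quad \mathbb E\,h(w)\ge\frac{h(u)+h(v)}2. \tag{1}$$

**Lemma 1.** *Let $K$ be a simplicial complex whose vertices are points of $\mathbb R^n$, invariant under a lattice $\Lambda$ of translations. Suppose that no closed vertex neighbourhood in the graph of $K$ contains two distinct $\Lambda$-equivalent vertices. Then $\Lambda$ acts freely on $|K|$, and $|K|/\Lambda$ is a simplicial complex whose vertices are the vertex orbits.*

*Proof.* The vertices of a simplex lie in distinct orbits. If two simplices have the same set of vertex orbits, translate one so that they share a vertex. Both then lie in the closed neighbourhood of that vertex, so they coincide. ∎

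## 3. Proof of Theorem A

### 3.1. A height function that forces agreement

The following lemma is the key step. By (1), it gives a subdivision of a product of simplices in which any two vertices of a cell agree in some factor. For $r=2$ this is the dissection of a cube into five tetrahedra. Write $[r]=\{1,\dots,r\}$.

**Lemma 2.** *Let $r\ge2$ and $t=2^r-1$. There is a function $h:[r]^t\to\mathbb R$ with the following property. If $u,v\in[r]^t$ differ in every coordinate, then there is a random word $w$ such that each $w_i$ is uniform on $\{u_i,v_i\}$ and*
$$\mathbb E\,h(w)<\frac{h(u)+h(v)}2 .$$

*Proof.* Let $n_c(w)$ be the number of occurrences of the letter $c$ in $w$. For $1\le c\le r-1$ put
$$\varphi_c(x)=\begin{cases}2t^2,&x<2^{c-1},\\-x^2,&x\ge2^{c-1},\end{cases}\qquad\qquad h(w)=\sum_{c=1}^{r-1}\varepsilon^c\,\varphi_c(n_c(w)).$$
There are finitely many pairs $u,v$, so it suffices to treat one pair for all small $\varepsilon>0$.

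*Choice of a letter.* The sets $D_c=\{i:\min(u_i,v_i)=c\}$, for $1\le c\le r-1$, partition $[t]$. Since $\sum_{c=1}^{r-1}2^c<t$, there is a least $c$ with $|D_c|>2^c$. Put
$$k=2^{c-1},\qquad D=D_c,\qquad d=|D|,\qquad E=D_1\cup\dots\cup D_{c-1}.$$
Then $d>2k$ and $|E|\le2k-2$. In $u$ and $v$, letters smaller than $c$ occur only in $E$, and the letter $c$ occurs only in $E\cup D$.

Let $p$ and $q$ count the occurrences of $c$ in $u|_E$ and $v|_E$. Then $p+q\le|E|$. After exchanging $u$ and $v$ if necessary, $p\le q$, and so $p<k$. At each position of $D$ exactly one of $u,v$ has the letter $c$. Hence, for some $0\le j\le d$,
$$n_c(u)=p+j,\qquad n_c(v)=q+d-j.$$
Put $q'=\max(q,k)$.

*The random word.* Toss a fair coin.

* On heads, set $w|_E=u|_E$ and $s=k-p$.
* On tails, set $w|_E=v|_E$ and choose $s\in\{q'-q,\ d\}$ at random, with mean $d-(k-p)$. This is possible because $q'-q\le k<d-(k-p)\le d$.

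Give $w$ the letter $c$ on a uniformly random $s$-element subset of $D$. On the rest of $D$, give it the other letter of $\{u_i,v_i\}$. Outside $E\cup D$, choose between $u_i$ and $v_i$ by fair coins.

Since $\mathbb E\,s=d/2$, each $w_i$ is uniform on $\{u_i,v_i\}$. In particular $\mathbb E\,n_c(w)=\frac12(n_c(u)+n_c(v))$.

*The inequality.* For $b<c$, the count $n_b(w)$ equals $n_b(u)$ on heads and $n_b(v)$ on tails. These terms of $h$ contribute equally to both sides. The terms with $b>c$ are $O(\varepsilon^{c+1})$. So it suffices to prove the strict inequality for $\varphi_c\circ n_c$, and we may add a linear function to $\varphi_c$. Put
$$\psi(x)=\varphi_c(x)+ax,\qquad a=q'+q+d\le2t.$$
For $0\le x<k$ we have $\psi(x)\ge2t^2$. For $x\ge k$ we have $\psi(x)=x(a-x)\le t^2$. Two facts follow.

1. On $\{q,\dots,q+d\}$, the minimum of $\psi$ is attained exactly at $q'$ and $q+d$.
2. On $\{p,\dots,p+d\}$, the minimum is attained at $k$. The only other possible minimizer is $p+d$, and only if $p=q$.

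For the second fact, note that $\psi(x)-\psi(k)=(x-k)(a-k-x)$ for $x\ge k$, and
$$a-k-x=(q'-k)+(q-p)+(p+d-x).$$

By construction $n_c(w)=k$ on heads and $n_c(w)\in\{q',q+d\}$ on tails. Therefore
$$\mathbb E\,\psi(n_c(w))\le\tfrac12\big(\psi(n_c(u))+\psi(n_c(v))\big),$$
and equality requires both $n_c(u)$ and $n_c(v)$ to be minimizers in their ranges.

If $n_c(v)=q+d$, then $n_c(u)=p<k$, which is not a minimizer. If $n_c(v)=q'$, then $n_c(u)=p+d-(q'-q)>k$. This is a minimizer only if $p=q=q'$, which contradicts $p<k\le q'$. So the inequality is strict. ∎

### 3.2. A coloured subdivision of $\mathbb R^m$

Write $\mathbf 1_A$ for the indicator vector of $A\subseteq[m]$, and $\mathbf 1=\mathbf 1_{[m]}$. Let
$$L=\mathbb Z^m+\tfrac16\mathbb Z\,\mathbf 1 .$$
The *colour* of a point of $L$ is its coset modulo $\mathbb Z^m$. We identify the six colours with $[6]$.

**Lemma 3.** *There is an $L$-invariant polytopal subdivision $\mathcal D$ of $\mathbb R^m$, with vertex set $L$, in which any two vertices $u,v$ of a common cell satisfy the following.*

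*(a) If their colours differ, then $\|u-v\|_\infty<1$.*

*(b) If their colours agree, then $u-v=\pm\mathbf 1_A$ with $|A|\le m/6$.*

*Proof.* Let $\mathcal D_0$ be the Delaunay subdivision of $L$. The vertex set of each of its cells is the set of points of $L$ nearest to some $y\in\mathbb R^m$. Let $u,v$ be two such points. Each is nearest to $y$ within its own colour class, so
$$\|u-y\|_\infty\le\tfrac12,\qquad\|v-y\|_\infty\le\tfrac12 .$$
If the colours differ, no coordinate of $u-v$ is an integer, and (a) follows.

Suppose the colours agree, and let $A=\{i:u_i\ne v_i\}$. For $i\in A$ we have $\{u_i,v_i\}=\{y_i-\frac12,\ y_i+\frac12\}$. So the coordinatewise minimum $u\wedge v$ and maximum $u\vee v$ are vertices of the same cell.

Consider the lattice points
$$z^+=(u\wedge v)+\tfrac16\mathbf 1,\qquad z^-=(u\vee v)-\tfrac16\mathbf 1.$$
A coordinatewise computation gives
$$\tfrac12\big(|z^+-y|^2+|z^--y|^2\big)=|u-y|^2+\frac m{36}-\frac{|A|}6 .$$
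Since $u$ is a nearest point, $|A|\le m/6$.

Now put $\mathcal D=\mathcal D_0[g]$, where $g(x)=-(x_1+\dots+x_m)^2$. Translations change $g$ by affine functions, so $\mathcal D$ is $L$-invariant. Suppose $u,v$ have the same colour and $u-v$ has entries of both signs. Then $u\wedge v$ and $u\vee v$ have the same midpoint as $u$ and $v$, while
$$g(u\wedge v)+g(u\vee v)<g(u)+g(v).$$
By (1), $u$ and $v$ lie in no common cell of $\mathcal D$. This proves (b). ∎

### 3.3. The product and its quotient

Take $h$ from Lemma 2 with $r=6$ and $t=63$. The product complex $\mathcal D^t$ subdivides $\mathbb R^{mt}$. Its vertices are the tuples $u=(u^1,\dots,u^t)\in L^t$. Give each vertex the height that $h$ assigns to its word of colours, and set
$$\mathcal P=\mathcal D^t[h].$$
This complex is $\mathbb Z^{mt}$-invariant, and it has the following property.

> $(*)$ If $u,v$ are vertices of a common cell of $\mathcal P$, then $u^i$ and $v^i$ have the same colour for some $i$.

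Indeed, otherwise Lemma 2 gives a random point of $\prod_i\{u^i,v^i\}$ with mean $(u+v)/2$ and with expected height below the average height of $u$ and $v$. All points of this product are vertices of any cell of $\mathcal D^t$ containing $u$ and $v$. This contradicts (1).

Let $C\subseteq\mathbb F_2^m$ be a maximal linear subspace whose nonzero words all have Hamming weight greater than $m/3$. By maximality, every word is within distance $m/3$ of $C$. This gives the Gilbert–Varshamov bound
$$|C|\ge\frac{2^m}{\sum_{j\le m/3}\binom mj}\ge2^{(1-H_2(1/3))m}=2^{\gamma m},$$
where $H_2$ is the binary entropy function.

Let $\Lambda$ be the lattice of all $(\lambda^1,\dots,\lambda^t)\in(\mathbb Z^m)^t$ such that

* all the $\lambda^i$ have the same reduction modulo $2$, and this reduction belongs to $C$;
* the coordinate sum of each $\lambda^i$ is divisible by $m$.

The first condition defines a subgroup of index $2^{mt}/|C|$ in $\mathbb Z^{mt}$. Hence
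$$[L^t:\Lambda]\le(6m)^t\,2^{mt-\gamma m}. \tag{2}$$

**Lemma 4.** *Suppose $u,v$ are vertices of a common cell of $\mathcal P$, and so are $u,v'$. The three vertices need not be distinct. If $\lambda=v-v'\in\Lambda$, then $\lambda=0$.*

*Proof.* The vertices $v$ and $v'$ have the same word of colours. By $(*)$, there is an $i$ for which $u^i$, $v^i$ and $v'^i$ all have the same colour. By Lemma 3(b),
$$\lambda^i=(v^i-u^i)-(v'^i-u^i)$$
has at most $m/3$ nonzero entries. Its reduction modulo $2$ lies in $C$, so that reduction is zero. By the definition of $\Lambda$, *every* $\lambda^j$ therefore lies in $2\mathbb Z^m$.

Fix $j$. If $u^j$ and $v^j$ have different colours, Lemma 3(a) gives $\|\lambda^j\|_\infty<2$. Hence $\lambda^j=0$.

If they have the same colour, then $v^j-u^j=\pm\mathbf 1_A$ and $v'^j-u^j=\pm\mathbf 1_{A'}$. Parity forces $A=A'$, so $\lambda^j$ is $0$ or $\pm2\cdot\mathbf 1_A$. In the latter case, $m$ divides $2|A|\le m/3$. So $A=\varnothing$, and again $\lambda^j=0$. ∎

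In particular, the vertices of each cell of $\mathcal P$ lie in distinct $\Lambda$-orbits. A total order on the orbits thus orders the vertices of every cell, compatibly with passage to faces. The associated pulling triangulation of $\mathcal P$ is $\Lambda$-invariant and has no new vertices.

By Lemmas 4 and 1, it descends to a simplicial triangulation of the flat torus $\mathbb R^{63m}/\Lambda$. Its number of vertices is bounded by (2).

For general $n\ge63$, write $n=63m+e$ with $0\le e\le62$. Take the product with $e$ three-vertex circles and triangulate it without new vertices. This gives
$$\Delta(T^n)\le2^n\cdot(3/2)^{62}\,(6m)^{63}\,2^{-\gamma m},$$
which is the stated asymptotic bound.

If $n\ge10^6$, then $m\ge15873$. At $m=15873$ we have $\gamma m>1296$, whereas $62\log_2(3/2)+63\log_2(6m)<1080$. The difference increases for larger $m$, so $\Delta(T^n)<2^n$. This proves Theorem A. ∎

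## 4. Proof of Theorem B

Two points of a ball of radius $R$ can be $2R$ apart, but in high dimension two typical points are only about $\sqrt2R$ apart. We show that the typical pairs already carry the homotopy type. The choice of lattice in Step 1 follows a standard argument from lattice coding; compare [P].

We use two classical theorems.

* **Minkowski–Hlawka** [H]. Let $f\ge0$ be continuous and compactly supported on $\mathbb R^n$, with $n\ge2$, and let $\varepsilon>0$. Then some lattice $\Lambda$ of covolume $1$ satisfies $\sum_{\lambda\in\Lambda\setminus0}f(\lambda)<\int f+\varepsilon$.
* **Smale** [Sm]. Consider a proper surjection between connected, locally compact, locally contractible, separable metric spaces. If its fibres are contractible and locally contractible, then it is a weak homotopy equivalence.

Throughout this section $n$ is large.

**Step 1: a lattice and a convex body.** Put $\delta=\sqrt{8\ln n/n}$. Let $B'$ be the ball about $0$ of volume $n^{-4}$, and let $B=B'/\sqrt{2+2\delta}$. Let $z,w$ be independent and uniform in $B$.

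If $z-w\notin B'$, then the cosine of the angle between $z$ and $w$ is less than $-\delta$. By the standard bound for spherical caps, this has probability at most $e^{-n\delta^2/2}=n^{-4}$.

The function $f(\lambda)=\Pr[z-w-\lambda\in B']$ has integral $n^{-4}$. Choose $\Lambda$ of covolume $1$ with $\sum_{\lambda\ne0}f(\lambda)\le2n^{-4}$, and let $\Omega$ be its open Voronoi cell. A point of $B'\setminus\Omega$ lies in $\lambda+B'$ for some nonzero $\lambda\in\Lambda$. Hence
$$\Pr[z-w\notin\Omega]\le3n^{-4}.$$

Define
$$G=\{z\in B:\ \Pr\nolimits_w[z-w\notin\Omega]\le n^{-3}\}.$$
The function $z\mapsto\operatorname{vol}(B\cap(z+\Omega))$ is continuous and even, and it is log-concave by the Brunn–Minkowski inequality. So $G$ is compact, convex and symmetric. Markov's inequality gives
$$\operatorname{vol}G\ge\tfrac12\operatorname{vol}B=2^{-n/2-O(\sqrt{n\log n})}.$$

If $z\notin\Omega$, a separating hyperplane shows that $\Pr_w[z-w\notin\Omega]\ge\frac12$. Thus $G\subset\Omega$, and $G$ embeds in $\mathbb R^n/\Lambda$.

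Say that two points *conflict* if their difference is not in $\Omega$. Every point of $G$ conflicts with at most a $2n^{-3}$ fraction of $G$, by volume.

**Step 2: the vertices.** Choose
$$N=\lceil n^2/\operatorname{vol}G\rceil\le2^{n/2+O(\sqrt{n\log n})}$$
independent uniform points of $\mathbb R^n/\Lambda$, and let $V\subset\mathbb R^n$ be their preimage. Put $U=(1-\frac1n)G$. We claim that the following holds with positive probability.

> $(**)$ For every $x\in\mathbb R^n$, the set $V\cap(x+U)$ contains a point that conflicts with no point of this set.

Fix $y\in\mathbb R^n$. By Chernoff's inequality, except with probability $e^{-\Omega(n^2)}$, the set $y+G$ contains at most $2n^2$ points of $V$ and the set $y+(1-\frac2n)G$ contains at least $n^2/10$. Here we use $(1-\frac2n)^n\to e^{-2}>\frac18$.

Condition on which sample points fall in $y+G$, assuming there are at most $2n^2$ of them. They are independent and uniform in $y+G$. Given its predecessors, each conflicts with one of them with probability at most $4/n$. So, except with probability $e^{-\Omega(n^2)}$, fewer than $n^2/20$ points conflict with a predecessor. The same holds for successors.

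Consequently, with probability $1-e^{-\Omega(n^2)}$, some point of $V\cap(y+(1-\frac2n)G)$ conflicts with no point of $V\cap(y+G)$.

Take a maximal family of disjoint translates $y+\frac1{2n}G$ in the torus. It has at most $(2n)^n/\operatorname{vol}G=e^{O(n\log n)}$ members, and the sets $y+\frac1nG$ cover the torus. By a union bound, the conclusion above holds for all these $y$ with positive probability. For $x\in y+\frac1nG$ we have
$$y+(1-\tfrac2n)G\ \subseteq\ x+U\ \subseteq\ y+G .$$
This proves $(**)$. Fix such a set $V$.

**Step 3: the complex.** Let $K$ consist of the finite sets $\sigma\subset V$ that contain no conflicting pair and for which
$$W_\sigma=\bigcap_{v\in\sigma}(v+U)\ne\varnothing .$$
This is a locally finite, $\Lambda$-invariant simplicial complex. The neighbours of a vertex $u$ lie in $u+\Omega$, which contains no two equivalent points. By Lemma 1, $K/\Lambda$ is a simplicial complex with at most $N$ vertices.

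It remains to show that $K$ is contractible. Consider
$$Z=\bigcup_{\sigma\in K}W_\sigma\times|\sigma|\ \subset\ \mathbb R^n\times|K| .$$
Both projections from $Z$ are proper, and their fibres are as follows.

* Over a point in the relative interior of $|\sigma|$, the fibre is the nonempty convex set $W_\sigma$.
* Over $x\in\mathbb R^n$, the fibre is the complex of conflict-free subsets of $V\cap(x+U)$. By $(**)$, this is a nonempty cone.

All these spaces and fibres are locally finite unions of compact convex sets, so they are locally contractible. Since the fibres over $\mathbb R^n$ are connected and the projection is proper, $Z$ is connected, and hence so is $|K|$.

Smale's theorem, applied to both projections, shows that $|K|$ is weakly contractible and hence contractible. Therefore $K/\Lambda$ is a $K(\mathbb Z^n,1)$, so it is homotopy equivalent to $T^n$. ∎

## 5. Proof of Theorem C

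We triangulate $\mathbb{CP}^{n-1}$ with at most $e^{17\sqrt n}$ vertices. Let $S=\{x\in\mathbb R_{\ge0}^n:\sum x_i=1\}$, and write $I_w$ for the support of $w\in S$.

### 5.1. A subdivision of the simplex

The polytopes used here are the balanced Hanner polytopes of Figiel, Lindenstrauss and Milman [FLM]. A related recursion is used for $\mathbb{RP}^n$ in [FHM+].

**Lemma 5.** *The simplex $S$ has a linear triangulation $\mathcal T$ in which adjacent vertices have intersecting supports, and*
$$\sum_{w\text{ a vertex of }\mathcal T}20^{|I_w|}\le e^{17\sqrt n}.$$

*Proof.* Define polar pairs of polytopes in $\mathbb R^{2^j}$ by $P_0=Q_0=[-1,1]$ and
$$P_{j+1}=\operatorname{conv}\big((Q_j\times0)\cup(0\times Q_j)\big),\qquad Q_{j+1}=P_j\times P_j .$$
They are invariant under sign changes of coordinates. Their nonnegative parts $P_j^+,Q_j^+$ satisfy the same recursion.

Let $a_j$ and $b_j$ be the sums of $20^{|\operatorname{supp}x|}$ over the vertices $x$ of $P_j^+$ and $Q_j^+$. Then $a_0=b_0=21$, $a_{j+1}\le2b_j$ and $b_{j+1}=a_j^2$. Thus $2a_{j+2}\le(2a_j)^2$ and $4b_{j+2}\le(4b_j)^2$, which gives
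$$a_{2j}b_{2j}\le(42\cdot84)^{2^j}\le e^{8.5\cdot2^j}.$$

First let $n=4^j$, and put $P=P_{2j}$ and $Q=Q_{2j}$. We have $\langle x,y\rangle\le1$ on $P^+\times Q^+$. If equality holds at a relative interior point of a face $F\times F'$, then by bilinearity it holds on that whole face. So
$$\Sigma=\{(x,y)\in P^+\times Q^+:\langle x,y\rangle=1\}$$
is a union of faces. Triangulate it without new vertices.

Apply Moreau's decomposition theorem [R, Theorem 31.5] to the conjugate functions $\frac12\|\cdot\|_P^2$ and $\frac12\|\cdot\|_Q^2$. It says that every $z\in\mathbb R^n$ is uniquely a sum $x+y$ with
$$\langle x,y\rangle=\|x\|_P^2=\|y\|_Q^2 .$$
Here $x_iy_i\ge0$ for all $i$, since otherwise a sign change would violate $\langle x,y\rangle\le\|x\|_P\|y\|_Q$. So $z\ge0$ implies $x,y\ge0$.

It follows that $(x,y)\mapsto(x+y)/\|x+y\|_1$ is a bijection $\Sigma\to S$. It is projective on each simplex, so it carries the triangulation of $\Sigma$ to a linear triangulation of $S$.

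Adjacent vertices $(x,y)$ and $(x',y')$ lie in a common face $F\times F'\subseteq\Sigma$. Hence $\langle x,y'\rangle=1$, and their images have intersecting supports. The weighted vertex count is at most $a_{2j}b_{2j}$.

For general $n$, choose $j$ with $n\le4^j<4n$ and restrict to a face. Then $2^j<2\sqrt n$. ∎

### 5.2. Subdividing the phases

Write $\mathbb{CP}^{n-1}=\{z\in\mathbb C^n:\sum|z_i|=1\}/S^1$, and put $\mu(z)=(|z_i|)_i\in S$.

For nonempty $I\subseteq[n]$, let $E_I=\mathbb R^I/\mathbb R\mathbf 1$, with the norm $\operatorname{osc}x=\max x_i-\min x_i$. Let $\Gamma_I$ be the image of $\mathbb Z^I$, and let $T_I=E_I/\Gamma_I$. Nonzero elements of $\Gamma_I$ have norm at least $1$. If $z_i\ne0$ for all $i\in I$, the arguments of these coordinates define a point $\theta_I(z)\in T_I$.

The lattice $\Gamma_I$ is of type $A^*_{|I|-1}$. Its Euclidean Voronoi tiling is the permutohedral tiling [CS, Chapter 21]. This tiling is *simple*: a face of codimension $k$ lies in exactly $k+1$ tiles, and any $k+1$ tiles that meet do so in a face of codimension $k$.

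The Voronoi tiling of $\frac1{20}\Gamma_I$ descends to a simple tiling of $T_I$ with $20^{|I|-1}$ tiles. Since $e_i-e_j\in\Gamma_I$, each tile has osc-diameter at most $\frac1{10}$.

For each vertex $w$ of $\mathcal T$, choose a translate $\mathcal V_w$ of this tiling of $T_{I_w}$. For a simplex $\sigma$ of $\mathcal T$, put $I_\sigma=\bigcup_{w\in\sigma}I_w$. Choose the translates generically, so that every restriction map
$$T_{I_\sigma}\to\prod_{w\in\sigma}T_{I_w}$$
is transverse to every product of open faces. Given faces $F_w$ of $\mathcal V_w$ for $w\in\sigma$, let $Y(\sigma,F)\subseteq T_{I_\sigma}$ be the preimage of $\prod_wF_w$.

**Lemma 6.** *If $Y(\sigma,F)$ is nonempty, then it is an embedded convex polytope. Its relative interior is the preimage of $\prod_w\operatorname{relint}F_w$.*

*Proof.* Lift a point of $Y(\sigma,F)$ to $a\in E_{I_\sigma}$. Let $\widetilde F_w$ be the lift of $F_w$ containing $a|_{I_w}$, and let $\widetilde Y$ be the preimage of $\prod_w\widetilde F_w$ in $E_{I_\sigma}$. The supports $I_w$ intersect pairwise, so the convex polyhedron $\widetilde Y$ has diameter at most $\frac15$. It therefore embeds in $T_{I_\sigma}$.

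Let $b\in Y(\sigma,F)$. For the same reason, any two coordinates of $b-a$ are within $\frac15$ of each other in $\mathbb R/\mathbb Z$. Since $\frac15<\frac13$, the point $b$ has a lift $\tilde b$ with $\operatorname{osc}(\tilde b-a)\le\frac15$. The restriction $\tilde b|_{I_w}$ differs from a point of $\widetilde F_w$ by a lattice vector of norm at most $\frac15+\frac1{10}<1$. That vector is zero, so $\tilde b\in\widetilde Y$.

The last assertion follows from transversality. ∎

### 5.3. A cell decomposition

Let $D(\sigma)\subseteq S$ be the dual block of $\sigma$. It consists of the points whose barycentric coordinates in $\mathcal T$ attain their maximum at every vertex of $\sigma$. It is a cone, with apex the barycentre $b_\sigma$, over $\dot D(\sigma)=\bigcup_{\tau\supsetneq\sigma}D(\tau)$.

Put $I=I_\sigma$ and $J=[n]\setminus I$. The coordinates in $I$ are positive on $D(\sigma)$. Define
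$$H(\sigma)=\{z\in\mathbb R_{>0}^I\times\mathbb C^J:\mu(z)\in D(\sigma)\},$$
and define $\dot H(\sigma)$ in the same way from $\dot D(\sigma)$.

We claim that $H(\sigma)$ is a ball with boundary $\dot H(\sigma)$. The $J$-coordinates of $b_\sigma$ vanish, so $\mu$ is affine on segments from $b_\sigma$. Thus $H(\sigma)$ is a cone over $\dot H(\sigma)$.

The tangent cone of $S$ at $b_\sigma$, modulo the directions of $\sigma$, is $\mathbb R^{|I|-|\sigma|}\times\mathbb R_{\ge0}^J$. Projection identifies $\dot D(\sigma)$ with the space of rays in this cone. Restoring the arguments of the $J$-coordinates identifies $\dot H(\sigma)$ with the sphere of rays in $\mathbb R^{|I|-|\sigma|}\times\mathbb C^J$. This proves the claim.

Now cover $\mathbb{CP}^{n-1}$ by the closed regions
$$R(w,X)=\{z:\mu(z)\in D(w),\ \theta_{I_w}(z)\in X\},$$
where $w$ is a vertex of $\mathcal T$ and $X$ is a tile of $\mathcal V_w$. By Lemma 5 there are at most $e^{17\sqrt n}$ regions.

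Every nonempty intersection of $\ell$ distinct regions has the form
$$\{z:\mu(z)\in D(\sigma),\ \theta_{I_\sigma}(z)\in Y(\sigma,F)\}\ \cong\ Y(\sigma,F)\times H(\sigma),$$
where $\ell=\sum_{w\in\sigma}(\operatorname{codim}F_w+1)$. To obtain the homeomorphism, use the circle action to make one fixed coordinate in $I_\sigma$ real and positive.

By Lemma 6 and the claim, this intersection is a ball of dimension $2n-1-\ell$. Its boundary consists exactly of its points that lie in some further region.

These intersections are therefore the closed cells of a regular CW decomposition of $\mathbb{CP}^{n-1}$. Its face poset is opposite to the poset of nonempty faces of the nerve of the cover. A regular CW complex is homeomorphic to the order complex of its face poset, and opposite posets have the same order complex. So the nerve is homeomorphic to $\mathbb{CP}^{n-1}$, and it has at most $e^{17\sqrt n}$ vertices.

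Together with the lower bound of [FHM+], this proves Theorem C. ∎
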